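\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
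\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\length}{length}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\title{Determinantal equations for Eisenstein Hecke algebras}
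\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give equations for Eisenstein components of Hida's Hecke algebra over an arbitrary totally real field, with no hypothesis on class groups. Over $\Q$, this removes Greenberg's conjecture from the pseudo-modularity theorem of Wake and Wang-Erickson and computes the Cohen--Macaulay type and embedding dimension at every Eisenstein point. In general, the noncommutative form of their theorem turns out to be equivalent to Leopoldt's conjecture, and the weakly Gorenstein conjecture has counterexamples over totally real fields other than $\Q$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the work of Ribet and of Mazur and Wiles, congruences between cusp forms and Eisenstein series have been a source of information about class groups. One can also ask what the class groups say about the singularity formed where the Eisenstein family meets the cuspidal locus. Wake and Wang-Erickson \cite{WWE18} answered this at any point of the ordinary eigencurve where a certain even Iwasawa module $X_\theta$ vanishes, as Greenberg's conjecture predicts. There the completed Hecke algebra is a pseudodeformation ring and a complete intersection. In \cite{WWE17} they obtained the same result integrally when $X_\theta=0$. Both proofs use Wiles's numerical criterion, which detects only complete intersections, and by a theorem of Wake \cite{Wak15} the Hecke algebra is not Gorenstein at an intersection point in the support of $X_\theta$.

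We describe the singularity without any such hypothesis, integrally, and over every totally real field. The answer is a determinantal ring. The Eisenstein ideal is generated by the entries of a matrix $Z$ of rank at most one, and the relations have the form $\Phi Z=0$ and $Z\Psi=0$, where $\Phi$ and $\Psi$ reduce to presentations of two Iwasawa modules.

\subsection{Setup}\label{ss:setup}

Let $p$ be an odd prime and $F$ a totally real field of degree $d$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. Write $\kappa$ and $\omega$ for the cyclotomic and Teichm\"uller characters. Fix a totally even character $\theta:G_F\to\cO^\times$ of finite order prime to $p$, and put $\chi=\omega^{-1}\theta$ and $\delta=\kappa\theta^{-1}$. Let $S$ be a finite set of finite places containing those above $p$ and those where $\theta$ ramifies, and let $G=G_{F,S}$. We assume that
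\begin{enumerate}[label=(\alph*),leftmargin=2.5em]
\item $\chi|_{G_v}\ne1$ for all $v\in S$,
\item $\chi|_{G_v}\ne\omega^{\pm1}$ for all $v\in S$ with $v\nmid p$, and
\item $\chi\ne\omega$.
\end{enumerate}
At a place $v\nmid p$ where $\theta$ ramifies, (a) and (b) are automatic.

Let $\Pi$ be the set of nearly ordinary Hilbert eigenforms $f$ of parallel weight $2$ with the following properties. The representation $\rho_f$ factors through $G$, has determinant $\delta$, and has residual semisimplification $1\oplus\chi^{-1}$; and for each $v\mid p$, the potentially unramified quotient character of $\rho_f|_{G_v}$ is residually trivial. The Hida Hecke algebra $\fH$ is the closed $\cO$-subalgebra of $\prod_{f\in\Pi}\overline{\Z}_p$ generated by the operators $T_v$ with $v\notin S$. Its cuspidal quotient $\h$ is defined using only the cusp forms in $\Pi$. \emph{We assume throughout that $\h\neq0$}, that is, that there is an Eisenstein congruence to study.

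Let $\Gamma$ be the maximal abelian pro-$p$ quotient of $G$. The Eisenstein series in $\Pi$ correspond to the representations $\nu\oplus\delta\nu^{-1}$, for $\nu$ a finite order character of $\Gamma$. They define a surjection $\fH\to\cO\lb\Gamma\rb$. Let $\I$ be its kernel and $I$ the image of $\I$ in $\h$. Let $W$ be the maximal pro-$p$ quotient of $\prod_{v\mid p}\cO_{F_v}^\times$. Choose a complement $W_0\simeq\Z_p^d$ to $W_{\rm tor}$, and let $\Lambda=\cO\lb W_0\rb$ be the weight algebra.

On the Galois side there is a universal nearly ordinary Cayley--Hamilton algebra
\[
E=\begin{pmatrix}R&B\\ C&R\end{pmatrix},
\]
recalled in \S\ref{ss:gma}. Its scalar ring $R$ is the nearly ordinary pseudodeformation ring, and it surjects onto $\fH$. With coefficients in $\F$, put
\[
r=\dim H^1(G,\F),\qquad m=\dim H^1_c(G,\chi),\qquad n=\dim H^1(G,\chi^{-1}),
\]
where $H^1_c$ consists of the classes that are trivial at the places above $p$. Thus $m$ is the rank of the $\chi$-part of the class group of the field cut out by $\chi$.

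\subsection{Main results}

An ideal generated by matrices means the ideal generated by their entries, and $I_2(Z)$ is the ideal of $2\times2$ minors of $Z$.

\begin{thmA}
\begin{enumerate}[leftmargin=2em]
\item The map $R\to\fH$ is an isomorphism, and $\h$ is finite and free over $\Lambda$.
\item Let $Z$ be an $m\times n$ matrix of variables. There are an $m\times m$ matrix $\Phi$, an $n\times(n-d)$ matrix $\Psi$, and elements $g_1,\dots,g_{r-1}$, all with entries in the maximal ideal of $\cO\lb t_1,\dots,t_r,Z\rb$, such that
\[
\fH\simeq\frac{\cO\lb t_1,\dots,t_r,Z\rb}{(I_2(Z),\ \Phi Z,\ Z\Psi,\ g_1,\dots,g_{r-1})},\qquad \I=(Z),\qquad \h=\fH/(\det\Phi).
\]
\item $B$ is an $\h$-module, and $\Hom_\Lambda(\h,\Lambda)\simeq\Sym^d_\h B$.
\end{enumerate}
\end{thmA}

The second half of \cite[Thm.\ E]{WWE18} identifies the whole cuspidal Cayley--Hamilton algebra. It is proved there under the additional assumption that an odd Iwasawa module is locally cyclic. We find the exact condition under which this statement holds. Let $Q(\h)$ be the total ring of fractions of $\h$.

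\begin{thmB}
The algebra $E\otimes_R\h$ maps isomorphically onto the image of $\h[G]$ in $M_2(Q(\h))$ if and only if Leopoldt's conjecture holds for $F$ and $p$. In particular, it does so whenever $F$ is abelian over $\Q$.
\end{thmB}

Recall that the \emph{type} of a Cohen--Macaulay local ring is the minimal number of generators of its dualizing module. For a prime $\q\supset I$ of $\h$, put $m(\q)=\dim B\otimes_R k(\q)$. This is the local number of generators of an Iwasawa module (see \eqref{eq:BC}).

\begin{corC}
The ring $\h_\q$ has type $\binom{m(\q)+d-1}{d}$. It is Gorenstein if and only if it is a complete intersection, if and only if $m(\q)=1$. For $p=5$ and $\chi$ the restriction of the quadratic character of $\Q(\sqrt{-47})$, the numbers $m(\q)$ with $p\notin\q$ are unbounded as $F$ varies.
\end{corC}

Wake's weakly Gorenstein conjecture \cite[Conj.\ 1.2]{Wak15} predicts that $\h_\q$ and $\fH_\q$ are Gorenstein when $F=\Q$ and $p\notin\q$. By Corollary C, it does not extend to totally real fields.

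\subsection{The ordinary eigencurve}

By the \emph{classical setting} we mean that of \cite[\S1.1]{WWE18}. There $F=\Q$, $p\geq5$, $p\nmid N\phi(N)$, the character $\theta$ is primitive modulo $Np$ and satisfies (a) and (c), and $S$ is the set of primes dividing $Np$. Up to a twist, our $R$, $\fH$, $\h$ and $\Lambda$ are then the rings $R^{\rm ord}_{\bar D}$, $\fH$, $\h$ and $\Lambda$ of that paper, whose notation we adopt. Thus $X$ and $\mathfrak X$ are the unramified and the $Np$-ramified Iwasawa modules of $\Q(\zeta_{Np^\infty})$, and $\xi_\chi$ is a characteristic power series of $X_\chi(1)$. Also $M_\Lambda=\Hom_\Lambda(\fH,\Lambda)$ is the module of $\Lambda$-adic forms, and $H$ is the Eisenstein part of the ordinary cohomology of the curves $X_1(Np^k)$. The assumption $\h\ne0$ is their assumption that $\xi_\chi$ is not a unit.

\begin{thmD}
In the classical setting, the following hold.
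\begin{enumerate}[leftmargin=2em]
\item $R\cong\fH\simeq\Lambda\lb Z\rb/(I_2(Z),\Phi Z,Z\Psi)$. The algebra $E\otimes_R\h$ acts faithfully on $H$, and $H$ is isomorphic to its second column $B\oplus\h$.
\item There are isomorphisms
\begin{align*}
\I/\I^2&\cong X_\chi(1)\otimes_\Lambda\mathfrak X^\#_{\chi^{-1}}(1),\\
M_\Lambda/\I M_\Lambda&\simeq\Lambda\oplus X_\chi(1)/\Fitt_\Lambda(X_\theta)X_\chi(1).
\end{align*}
\item Let $\q$ be a prime of $\h/I=\Lambda/\xi_\chi$, maximal or not, and let $m(\q)$ and $s(\q)$ be the minimal numbers of generators of $X_\chi(1)_\q$ and $X_{\theta,\q}$. Then $\fH_\q$ has embedding dimension $\dim\Lambda_\q+m(\q)(s(\q)+1)$. It is a complete intersection if $s(\q)=0$, and it has type $m(\q)+1$ otherwise.
\end{enumerate}
\end{thmD}

Theorems A and E of \cite{WWE18} are contained in the case where $\q$ has height one in $\Lambda$ and $s(\q)=0$. The statement about $H$ implies that Sharifi's map $\Upsilon$ is an isomorphism; Ohta \cite{Oht20} has proved cases of Sharifi's conjecture by a different method.

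\begin{rem}
We do not prove the weakly Gorenstein conjecture over $\Q$. It is equivalent to the equalities $m(\q)=1$ and $s(\q)=0$ at height one primes, which are open consequences of Greenberg's conjecture. We also leave aside the level-raising places excluded by (b), and the exceptional characters excluded by (a). For the latter, see \cite{BDP22,Mak26}.
\end{rem}

\subsection{Earlier work and method}

Integral $R=\mathbb T$ theorems under cyclicity hypotheses on Selmer groups go back to Skinner and Wiles \cite{SW97}; see also \cite{BK13}. Without such hypotheses, Skinner and Wiles \cite{SW99} and Pan \cite{Pan22} proved modularity theorems when the field cut out by $\chi$ is abelian over $\Q$. Dotto and Thorne \cite{DT26} recently treated arbitrary $F$, for cyclotomic determinant and $\chi|_{G_{F(\zeta_p)}}\ne1$, and they announce that the last condition can be removed. These theorems allow more general ramification than we do. They concern the points of $R$, and do not determine its ring structure.

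We first show, by Mazur's obstruction argument \cite{Maz89}, that $R$ has a presentation of the shape in Theorem A. That pseudodeformation rings are the weight zero parts of graded rings is due to Bella\"iche and Chenevier \cite[\S1.3]{BC09}, and Wang-Erickson \cite{WE18} has given general cohomological presentations of them. Our main observation is that the numbers of relations fall exactly in the range where the \emph{generic} cuspidal ring of this shape is Cohen--Macaulay. This is used twice. First, it makes the cuspidal part of $\Spec R$ highly connected. We can then run the Skinner--Wiles argument on $\Spec R$ itself, where the reducible locus is small however large the Selmer groups are. The patching step follows \cite{SW99}, in the form developed by Pan \cite{Pan22} and by Newton and Thorne \cite{NT23}. Second, it rules out embedded primes, so that reducedness follows from the vanishing of adjoint Selmer groups \cite{NT23}. Reading off dualizing modules from an explicit model is in the spirit of Manning \cite{Man21}.

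\subsection{Outline}

Section \ref{s:det} contains the commutative algebra. In \S\ref{s:def} we present $R$, and in \S\ref{s:mod} we prove Theorem A. The other results are deduced in \S\ref{s:app}.

\subsection{Notation and conventions}

We write $I_v\subset G_v$ for inertia and decomposition groups, and use arithmetic Frobenius elements. The Leopoldt defect is $\fd_F\le d-1$, so that $\Gamma$ has rank $1+\fd_F$. We abbreviate ``maximal Cohen--Macaulay'' to MCM, and use freely the facts on depth and dualizing modules in \cite[Ch.\ 1--3]{BH93}.

\section{Some determinantal rings}\label{s:det}

In this section we study the generic version of the ring in Theorem A. Fix integers $m,r\ge1$ and $n\ge d\geq1$, and put $s=n-d$.

\subsection{Modules of covariants}

Let $P$ be a power series ring over $\cO$, of dimension $a$. Let $b=(b_i)$ be a column of $m$ variables of weight $1$, and $c=(c_j)$ a row of $n$ variables of weight $-1$. Put $\cT=P[b,c]$ and $Z=(z_{ij})=bc$. For a graded $\cT$-module $M$, we write $M_k$ for the $(\m_P,Z)$-adic completion of its weight $k$ part.

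\begin{lem}\label{lem:cov}
\begin{enumerate}[leftmargin=2em]
\item $\cT_0=P\lb Z\rb/I_2(Z)$, of dimension $a+m+n-1$. The module $\cT_1$ is generated by the $b_i$ subject to $z_{ij}b_k=z_{kj}b_i$, and symmetrically for $\cT_{-1}$. For $k\ge0$, $\cT_k=\Sym^k_{\cT_0}\cT_1$.
\item $\cT_k$ is MCM if $-m<k<n$. Its depth is at least $a+m$ if $k\le-m$, and at least $a+n$ if $k\ge n$.
\item $\cT_{n-m}$ is a dualizing module, and $\Hom(\cT_k,\cT_{n-m})=\cT_{n-m-k}$ for $-m<k<n$.
\end{enumerate}
\end{lem}

\begin{proof}
The binomial relations in (1) identify any two ways of writing the same monomial in $b$ and $c$, which proves (1). For the depths and the dualizing module we may replace $P$ by $\F$, by flatness. Then $\cT_k$ is the Segre product $\F[b](k)\,\#\,\F[c]$. Suppose $m,n\ge2$. By the K\"unneth formula \cite[Thm.\ 4.1.5]{GW78}, its local cohomology below the top degree consists of $H^m_{(b)}(\F[b])(k)\,\#\,\F[c]$ in degree $m$ and $\F[b](k)\,\#\,H^n_{(c)}(\F[c])$ in degree $n$. The first vanishes unless $k\le-m$, and the second unless $k\ge n$. The dualizing module is $\F[b](-m)\,\#\,\F[c](-n)$ by \cite[Thm.\ 4.3.1]{GW78}. The two sides of the formula in (3) agree off $V(Z)$ and have depth at least $2$ along it, so they are equal.

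If $m=1$, then $\cT_0$ is regular, and $\cT_k\simeq\cT_0$ and $\cT_{-k}\simeq(Z)^k$ for $k\geq0$. The assertions follow directly. The case $n=1$ is symmetric.
\end{proof}

\subsection{The generic ring}\label{ss:generic}

In this subsection $\Phi$ and $\Psi$ are matrices of variables, of sizes $m\times m$ and $n\times s$, and $P=\cO\lb t_1,\dots,t_r,\Phi,\Psi\rb$. Put
\[
\cA=\cT/(\Phi b,\ \det\Phi,\ c\Psi),\qquad\text{so that}\qquad \cA_0=\cT_0/(\Phi Z,\ \det\Phi,\ Z\Psi).
\]
Since $\det\Phi\cdot b_i\in(\Phi b)$, the relation $\det\Phi$ is redundant in positive weights. The ideal of relations in weight $k\geq1$ is $\cT_{k-1}$ times its weight $1$ part, so $\cA_k=\Sym^k_{\cA_0}\cA_1$. Off $V(Z)$, the module $\cA_1$ is invertible and $\cA_k=\cA_1^{\otimes k}$ for all $k\in\Z$.

\begin{prop}\label{prop:generic}
\begin{enumerate}[leftmargin=2em]
\item $\cA_0$ is Cohen--Macaulay of dimension $a+d-1$. The module $\cA_k$ is MCM for $0\le k\le d+1$, and $\cA_d$ is a dualizing module.
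\item There is an exact sequence $0\to\cA_{-1}\to\cC\to\cK\to0$, where $\cC$ is MCM and $\cK$ is Cohen--Macaulay with support $V(Z)$. This support has codimension $d$.
\end{enumerate}
\end{prop}

\begin{proof}
Where $z_{ij}$ is invertible, the relations solve for the $i$th column of $\Phi$ and the $j$th row of $\Psi$, so they have codimension $m+s$ in $\Spec\cT_0$. Also $\cA_0/(Z)=P/(\det\Phi)$ is a domain of dimension $a-1$. Hence $\dim\cA_0\le a+d-1$.

Treating $b=0$ and $b\neq0$ separately, and likewise for $c$, a dimension count shows that $(\Phi b,c\Psi)$ is a regular sequence in $\cT$. We use Northcott's description \cite{Nor63} of the ideal linked to $(b)$ by $(\Phi b)$: the sequence
\[
0\to\cT/(b)\xrightarrow{\det\Phi}\cT/(\Phi b)\to\cT/(\Phi b,\det\Phi)\to0
\]
is exact. Its first map lifts to the map of Koszul complexes dual to $\bigwedge^\bullet\Phi$, which is an isomorphism in degree $m$. Cancelling these two top terms in the mapping cone gives a resolution of $\cT/(\Phi b,\det\Phi)$ of length $m$ by sums of $\cT(-i)$ with $0\le i\le m-1$. Tensor it with the Koszul complex on $c\Psi$, which involves a disjoint set of variables. We obtain a resolution $\mathcal F_\bullet$ of $\cA$ of length $m+s$ by sums of $\cT(j)$ with $-m<j\le s<n$. We also obtain
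\begin{equation}\label{eq:ext}
\Ext^{m+s}_\cT(\cA,\cT)\simeq\bigl((b)\cdot\cT/(\Phi b,c\Psi)\bigr)(m-s).
\end{equation}

A module with a finite resolution $M_\bullet$ has depth at least $\min_i(\depth M_i-i)$. In weight $0$, all terms of $\mathcal F_\bullet$ are MCM over $\cT_0$. So $\depth\cA_0\ge a+m+n-1-(m+s)=a+d-1$, and $\cA_0$ is Cohen--Macaulay of this dimension. The same resolution computes its dualizing module $\Ext^{m+s}_{\cT_0}(\cA_0,\cT_{n-m})$. By Lemma \ref{lem:cov}(3), this is the weight $n-m$ part of \eqref{eq:ext}, which is $\cA_d$.

For $1\le k\le d+1$, resolve $\cA_k$ by the Koszul complex on $(\Phi b,c\Psi)$. It has copies of $\cT_{k-i+j}$ in degree $i+j$, with $0\le i\le m$ and $0\le j\le s$. Such a term can fail to be MCM only if $k-i+j\ge n$, which forces $i\le1$. Its depth minus its degree is then at least $a+n-(s+1)=a+d-1$. This proves (1).

In weight $-1$, the only terms of $\mathcal F_\bullet$ that may fail to be MCM are copies of $\cT_{-m}$ in degrees at most $m$. So $\depth\cA_{-1}\ge a$. The module $\cC=\Hom(\cA_{d+1},\cA_d)$ is MCM by (1), and multiplication gives a map $\cA_{-1}\to\cC$ that is an isomorphism off $V(Z)$. It is injective because $\dim V(Z)<\depth\cA_{-1}$. Its cokernel $\cK$ is supported on $V(Z)$ and has depth at least $a-1$. It remains to see that $\cK$ is nonzero at the generic point of $V(Z)$. There $\Phi$ has corank one, so the faithful module $\cA_1$ is cyclic, hence free on some $\beta$. The map becomes $\cA_{-1}\to\cA_0$, $\gamma\mapsto\beta\gamma$, whose image lies in $(Z)$.
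\end{proof}

When $d=1$, let $\Delta_1,\dots,\Delta_n$ be the signed maximal minors of $\Psi$.

\begin{lem}\label{lem:mu}
If $d=1$, there is a homomorphism $\mu:(Z)\to\cA_1$ with $\mu(z_{ij})=\Delta_jb_i$. It generates $\Hom_{\cA_0}((Z),\cA_1)/\cA_1\simeq P/(\det\Phi)$.
\end{lem}

\begin{proof}
By Cramer's rule $c_l\Delta_j=c_j\Delta_l$, so $z_{kl}\Delta_jb_i=z_{ij}\Delta_lb_k$. As $\cA_1$ has no $(Z)$-torsion, $\mu$ is well defined. The quotient in the statement is $\Ext^1(\cA_0/(Z),\cA_1)$, the dualizing module of the hypersurface $P/(\det\Phi)$. Thus $\mu$ gives an element of this ring, and we must show that it is a unit.

Localize at a point of $V(Z)$ where $\Phi$ has corank one and some $\Delta_j$ is invertible. There $\cA_1$ is free on some $\beta$, the ideal $(Z)$ is generated by $\beta c_j$, and $\mu(\beta c_j)=\Delta_j\beta$. So $\mu$ is an isomorphism, and hence a generator. The remaining points have codimension at least $2$ in $V(Z)$. Krull's principal ideal theorem finishes the proof.
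\end{proof}

\subsection{Specialization}\label{ss:spec}

Now let $\Phi$, $\Psi$ and $g=(g_1,\dots,g_{r-1})$ have entries in the maximal ideal of $\cO\lb t,Z\rb$. Let $\bx$ be the sequence in $\cA_0$ made of the $g_i$ and the differences between the generic matrix entries and the given ones. Its length is $\ell=a-2$, so $\dim\cA_0=\ell+d+1$, and
\[
\cA_0/\bx=\cO\lb t,Z\rb/(I_2(Z),\ \Phi Z,\ Z\Psi,\ g,\ \det\Phi).
\]

\begin{cor}\label{cor:spec}
\begin{enumerate}[leftmargin=2em]
\item If $\Spec\cA_0/(\bx,\varpi)$ is the union of two proper closed subsets, then their intersection has dimension at least $d-1$.
\item If $\dim\cA_0/\bx\le d+1$, then $\bx$ is regular on every MCM $\cA_0$-module. In particular, $\cA_0/\bx$ is Cohen--Macaulay of dimension $d+1$, with dualizing module $\Sym^d(\cA_1/\bx)$.
\end{enumerate}
\end{cor}

\begin{proof}
A Cohen--Macaulay local ring is connected in codimension one. By Grothendieck's connectedness theorem \cite[\S19.2]{BS13}, the quotient of a complete such ring of dimension $D$ by $k$ elements is connected in dimension $D-1-k$. This gives (1). In (2), $\bx$ is part of a system of parameters.
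\end{proof}

\section{Nearly ordinary pseudorepresentations}\label{s:def}

In this section we recall the universal object $E$ and show that its cuspidal part is a specialization of the generic ring.

\subsection{The universal generalized matrix algebra}\label{ss:gma}

By a \emph{GMA} we mean an associative algebra $\sm{A}{B'}{C'}{A}$ as in \cite[\S1.3]{BC09}, where $A$ is a complete Noetherian local $\cO$-algebra with residue field $\F$, and $B'$ and $C'$ are finite $A$-modules with $B'C'\subset\m_A$. Associativity amounts to $(bc)b'=(b'c)b$ and $(bc)c'=(bc')c$. Fix a complex conjugation $\iota\in G$. We consider continuous representations $\rho$ of $G$ in GMAs such that the diagonal entries lift $(1,\chi^{-1})$, $\det\rho=\delta$, and $\rho(\iota)=\sm100{-1}$.

\begin{defn}
Such a $\rho$ is \emph{nearly ordinary} if for each $v\mid p$ there is $x_v\in B'$ such that $\sm1{x_v}01$ conjugates $\rho|_{G_v}$ into lower triangular form. We write $\alpha_v:G_v\to1+\m_A$ for the first diagonal character of that form.
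\end{defn}

Choose $g_v\in G_v$ with $\chi(g_v)\neq1$. For any $\rho$, Hensel's lemma gives a unique $x_v$ that makes $\rho(g_v)$ lower triangular. So being nearly ordinary is a closed condition. The universal Cayley--Hamilton algebra \cite[\S\S5.5--5.6]{WWE18} is a GMA for the idempotents $(1\pm\rho(\iota))/2$. Imposing our conditions on it gives a universal nearly ordinary representation $\rho:G\to E^\times$. The algebra $E$ is spanned over $R$ by $\rho(G)$, and $R$ is topologically generated by traces. By local class field theory, the $\alpha_v$ make $R$ an $\cO\lb W\rb$-algebra. For $f\in\Pi$, the span of $\rho_f(G)$ is a GMA in which $\rho_f$ is nearly ordinary. This defines the surjection $R\to\fH$.

Let $J=BC\subset R$ be the reducibility ideal.

\begin{lem}\label{lem:dense}
Let $x$ be a field-valued point of $R$ with $x(J)\neq0$, at which $\delta\alpha_v^{-2}$ has infinite order for some $v\mid p$. Then the corresponding representation $\rho_x$ has Zariski dense image in $\mathrm{PGL}_2$.
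\end{lem}

\begin{proof}
It is absolutely irreducible with infinite projective image. If the image is not dense, then $\rho_x\simeq\rho_x\otimes\eta$ for a quadratic character $\eta\neq1$. Reducing traces modulo $\m_R$ shows that $\eta=\chi$. By (a), twisting by $\eta$ then exchanges the two diagonal characters of $\rho_x|_{G_v}$. So their ratio $\delta\alpha_v^{-2}$ has order $2$, a contradiction.
\end{proof}

\subsection{Galois cohomology}

Let $H^i_c(G,-)$ be the cohomology of the mapping fibre of the restriction $C^\bullet(G,-)\to\bigoplus_{v\mid p}C^\bullet(G_v,-)$. For $v\in S$ with $v\nmid p$, conditions (a) and (b) give $H^*(G_v,\chi^{\pm1})=0$. So $H^*_c(G,\chi)$ is the usual compactly supported cohomology, and $H^3_c(G,\chi)$ is dual to $H^0(G,\chi^{-1}\omega)$, which vanishes by (c). The Euler characteristic formulas now give
\begin{equation}\label{eq:h2}
\dim H^2(G,\F)=r-1,\quad\dim H^2_c(G,\chi)=m,\quad\dim H^2(G,\chi^{-1})=n-d.
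\end{equation}
The same local vanishing shows, by \cite[Thm.\ 1.5.5]{BC09}, that $\rho|_{G_v}$ is a sum of two characters for these $v$. In particular $\rho(I_v)$ is finite.

Modulo $J$, the diagonal entries of $\rho$ are characters $\nu$ and $\delta\nu^{-1}$, and $\nu$ identifies $R/J$ with $\cO\lb\Gamma\rb$. Put $\tilde\chi=\nu^2\delta^{-1}$. For a finitely generated $R/J$-module $L$, the universal property applied to triangular GMAs gives
\begin{equation}\label{eq:BC}
\Hom_R(B,L)=H^1_c(G,L\otimes\tilde\chi),\qquad\Hom_R(C,L)=H^1(G,L\otimes\tilde\chi^{-1}),
\end{equation}
as in \cite[\S4.1]{WWE17}. Here we use that each class has exactly one cocycle vanishing at $\iota$. Cusp forms have irreducible Galois representations, so $\h\ne0$ implies $m\geq1$.

\subsection{The presentation}

\begin{prop}\label{prop:pres}
Let $P=\cO\lb t_1,\dots,t_r\rb$ and $\cT=P[b,c]$. There are $\Phi$, $\Psi$ and $g$ as in \S\ref{ss:spec} such that $R$, $B$ and $C$ are the parts of weight $0$, $1$ and $-1$ of $\bigl(\bigoplus_k\cT_k\bigr)/(\Phi b,c\Psi,g)$.
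\end{prop}

\begin{proof}
By Lemma \ref{lem:cov}(1), $\mathcal E=\sm{\cT_0}{\cT_1}{\cT_{-1}}{\cT_0}$ is the free GMA on the $t_i$, $b_i$ and $c_j$. Let $\mathfrak M$ be its radical. By \eqref{eq:BC}, the spaces $\m_R/(\m_R^2,\varpi,J)$, $B/\m_RB$ and $C/\m_RC$ have dimensions $r$, $m$ and $n$. So there is a surjection $\mathcal E\to E$ that is an isomorphism on these three cotangent spaces. Let $K$ be its kernel.

Let $\tilde E\to E$ be a surjection of GMAs whose kernel $\sm\fa\fb\fc\fa$ is killed by the radical of $\tilde E$. Lift $\rho$ to a continuous map $\tilde\rho$ of determinant $\delta$, and lift the $x_v$. The failure of $\tilde\rho$ to be multiplicative is a $2$-cocycle $(z_\fa,z_\fb,z_\fc)$ with values in $\fa\oplus\fb(\chi)\oplus\fc(\chi^{-1})$. Write the conjugate of $\tilde\rho|_{G_v}$ by the lifted unipotent matrix as $\sm1{y_v}01$ times a lower triangular matrix. Then $dy_v=z_\fb|_{G_v}$. Changing the lifts changes $(z_\fa,(z_\fb,(y_v)_v),z_\fc)$ by an arbitrary coboundary. So we obtain a class in
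\[
\bigl(H^2(G,\F)\otimes\fa\bigr)\oplus\bigl(H^2_c(G,\chi)\otimes\fb\bigr)\oplus\bigl(H^2(G,\chi^{-1})\otimes\fc\bigr),
\]
functorial in $\tilde E$. If it vanishes, then $\rho$ has a nearly ordinary lift. Indeed, as $p$ is odd, the normalization at $\iota$ can be restored by a conjugation.

Apply this to $\tilde E=\mathcal E/(\mathfrak MK+K\mathfrak M)$. We get linear maps from the duals of $\fa$, $\fb$ and $\fc$ to the three groups in \eqref{eq:h2}. These maps are injective. For a nonzero functional in the kernel would define a quotient $E'$ of $\tilde E$ such that $E'\to E$ has a nonzero kernel and, by universality, a section. The section is an isomorphism on cotangent spaces, hence surjective, which is absurd.

By Nakayama's lemma, $K$ is therefore generated by $r-1$ elements of $\cT_0$, $m$ elements of $\cT_1$ and $n-d$ elements of $\cT_{-1}$, some of which may be zero. Write them as $g$, $\Phi b$ and $c\Psi$. The entries lie in the maximal ideal because the generators of $\mathcal E$ were chosen minimally.
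\end{proof}

Fix such a presentation and put $R^c=R/(\det\Phi)$. In the notation of \S\ref{ss:spec},
\begin{equation}\label{eq:special}
R^c=\cA_0/\bx,\qquad B=\cA_1/\bx,\qquad C\otimes_RR^c=\cA_{-1}/\bx.
\end{equation}
The element $\det\Phi$ kills $B$ and $J=(Z)$. So it vanishes at every irreducible point, and $R\to\h$ factors through $R^c$. Since $\Phi$ presents $B/JB$ over $R/J$, we have $\Spec R^c=\Supp B$ as sets.

\begin{lem}\label{lem:xi}
The image $\xi$ of $\det\Phi$ in $\cO\lb\Gamma\rb$ is not a zero divisor. Consequently $R\to R^c\times R/J$ is injective, and $\dim R^c/JR^c=1+\fd_F$.
\end{lem}

\begin{proof}
Each component of the reduced ring $\cO\lb\Gamma\rb$ has a $\Qpb$-point where $\tilde\chi$ has finite order. At such a point the classes in $H^1_c(G,\tilde\chi)$ are everywhere unramified, so they vanish by the finiteness of class numbers. By \eqref{eq:BC}, $\xi$ is nonzero there. Now if $y\det\Phi\in J$, then $y\in J$, and so $y\det\Phi=0$.
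\end{proof}

\section{Pseudo-modularity}\label{s:mod}

In this section we prove Theorem A. Call a $\Qpb$-point of $R$ \emph{of weight two} if $W$ acts on it through a character of finite order. Until \S\ref{ss:bc} we make the following assumptions, which will be removed by base change:
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item $d$ is even and $S$ consists of the places above $p$;
\item $[F_v:\Q_p]\ge2$ for all $v\mid p$, and $\fd_F\le d-3$;
\item $W_{\rm tor}$ acts trivially on some cusp form in $\Pi$.
\end{enumerate}

\subsection{Hida modules}

Let $D$ be the totally definite quaternion algebra over $F$ that is split at all finite places. The finite stabilizer groups arising from its spaces of automorphic forms have bounded order; let $p^{c}$ bound the $p$-parts of these orders. Let $j\geq1$, and let $Q$ be a finite set of places $q\notin S$ with $\mathrm Nq\equiv1\pmod{p^{j+c}}$. Let $\Delta_Q$ be the product over $q\in Q$ of the quotients of order $p^j$ of the groups $k(q)^\times$. For $q\in Q$, choose a Frobenius lift $\phi_q$ and a generator $\tau_q$ of tame inertia, with image $\gamma_q\in\Delta_Q$.

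The definition of $R$ makes sense with $S\cup Q$ in place of $S$. Let $R_Q$ be the largest quotient of the resulting ring on which $W_{\rm tor}$ acts trivially, and put
\[
f_Q=\prod_{q\in Q}\bigl(\theta(\phi_q)(\tr\rho(\phi_q))^2-(1+\mathrm Nq)^2\bigr)\in R_Q.
\]

\begin{lem}\label{lem:hida}
There are finite free $\Lambda[\Delta_Q]$-modules $M_Q$, with commuting actions of the $\Lambda$-algebras $R_Q$, that have the following properties.
\begin{enumerate}[leftmargin=2em]
\item $M=M_\emptyset$ is a nonzero $\h$-module, and every weight two point of $\Supp M$ comes from a cusp form in $\Pi$.
\item $\tr\rho(\tau_q)$ acts on $M_Q$ as $\gamma_q+\gamma_q^{-1}$.
\item There are $R_Q$-linear maps in both directions between $M^{\oplus2^{|Q|}}$ and the coinvariants $(M_Q)_{\Delta_Q}$, whose two composites are multiplication by $f_Q$.
\end{enumerate}
\end{lem}

\begin{proof}
This is Hida's construction \cite{Hid89}. We recall it to make clear that no condition on the residual representation is needed. Identify $W_0$ with $W/W_{\rm tor}$, and let $A_k=\cO[W_0/p^kW_0\times\Delta_Q]$. Consider $A_k$-valued forms on $D^\times$ with central character $\theta^{-1}$, on which $\sm{u_1}{*}{*}{u_2}\in K_0(p^lQ)$ acts by $\theta^{-1}(u_{2,p})[u_1/u_2]$. For $l$ large in terms of $k$, the character $[u_1/u_2]$ kills all the stabilizers, by the choice of $c$. The other factor has order prime to $p$. So this space is free over $A_k$, and its formation commutes with change of coefficients.

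Take the summand on which the operators $U_v-1$ for $v\mid p$, and $T_v-1-\chi^{-1}(\mathrm{Fr}_v)$ for $v\notin S\cup Q$, are topologically nilpotent. It does not depend on $l$, because the $U_v$ lower the level. Let $M_Q$ be the inverse limit of these summands over $k$. Forms that factor through the reduced norm do not contribute, since their $U_v$-eigenvalues are not units. So the Jacquet--Langlands correspondence and local--global compatibility give the action of $R_Q$, with $T_v=\tr\rho(\mathrm{Fr}_v)$, and they give (1) and (2). The non-vanishing of $M$ is (iii).

In (3), the first map is the sum of the degeneracy maps. Its composite with the corresponding trace maps is the tensor product over $q\in Q$ of the matrices
\[
\begin{pmatrix}1+\mathrm Nq&T_q\\ \theta(\phi_q)T_q&1+\mathrm Nq\end{pmatrix}.
\]
Define the second map by following the trace maps with the negatives of the adjugates of these matrices. The composite on $M^{\oplus2^{|Q|}}$ is then $f_Q$. The other composite can be computed on each automorphic representation $\pi$. If $\pi$ is Steinberg at some $q\in Q$, then both it and $f_Q$ vanish. Otherwise the $\pi$-parts of the two modules have the same dimension, and $f_Q(\pi)\neq0$ because each $\pi_q$ is generic. So this composite is again $f_Q$.
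\end{proof}

\subsection{Patching at a prime of dimension one}

Call a prime $\p$ of $R_\emptyset$ \emph{good} if $p\in\p$, $\dim R_\emptyset/\p=1$, $J\not\subset\p$, and $\alpha_v\not\equiv1\pmod\p$ for every $v\mid p$. The next result is a version of property (P1) of \cite{SW99}. We include a proof, using the technique of \cite{Pan22,NT23}, since we need it for the ring $R$ and for an arbitrary field $F$.

\begin{prop}\label{prop:patch}
If $\p\in\Supp M$ is good, then $\Supp M$ contains every irreducible component of $\Spec R_\emptyset$ through $\p$.
\end{prop}

\begin{proof}
Let $V$ be the normalization of $R_\emptyset/\p$, with uniformizer $u$ and fraction field $L$. Let $x:R_\emptyset\to V$ be the natural map. Choose $b_0\in B$ and $c_0\in C$ so that $z=x(b_0c_0)$ has minimal valuation. The maps $b\mapsto x(bc_0)/z$ and $c\mapsto x(b_0c)$ define a representation $\rho_x:G\to\mathrm{GL}_2(V)$. Put $\fg=\ad^0\rho_x$, $V_k=V/u^k$ and $\fg_k=\fg/u^k$. The characters $x\circ\alpha_v$ have infinite order. By Lemma \ref{lem:dense}, $G$ has Zariski dense projective image. So does the image $G_\infty$ of $G_{F(\mu_{p^\infty})}$ in $G$, since it contains the commutator subgroup.

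\emph{Step 1: auxiliary places.} Let $\varphi$ be a cocycle with nonzero class in $H^1(G,\fg_L(1))$. Its restriction to $G_\infty$ is nonzero because $\fg_L^{G_\infty}=0$. Thus $(1+\epsilon\varphi)\rho_x$ is a nontrivial deformation of an absolutely irreducible representation of $G_\infty$, and so its trace is not constant. Hence $\tr(\varphi(\sigma)\rho_x(\sigma))\ne0$ for $\sigma$ in a nonempty open subset of $G_\infty$. For these $\sigma$ we have $\varphi(\sigma)\notin(\sigma-1)\fg_L$. By density, we can take $\rho_x(\sigma)$ to have distinct eigenvalues. So there are $\sigma_1,\dots,\sigma_e\in G_\infty$, each with distinct eigenvalues, such that
\begin{equation}\label{eq:kill}
H^1(G,\fg(1))\to\textstyle\prod_i\fg/(\sigma_i-1)\fg
\end{equation}
has finite kernel. By Chebotarev's theorem, choose for each $j$ a set $Q_j$ of $e$ places of norm $1$ modulo $p^{j+c}$, whose Frobenius elements tend to $\sigma_1,\dots,\sigma_e$ in $G$ as $j\to\infty$. Write $R_j$, $M_j$ and $f_j$ for the objects attached to $Q_j$. The images of the $f_j$ in $R_\emptyset$ tend to $\prod_i(\theta(\sigma_i)(\tr\rho(\sigma_i))^2-4)$, which is not in $\p$.

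\emph{Step 2: derivations.} We claim that for each $k$, and all $j$ large in terms of $k$,
\begin{equation}\label{eq:der}
\length\Der_\Lambda(R_j,V_k)\le ek+O(1).
\end{equation}
Here $O(1)$ is independent of $k$ and $j$, and $h^i$ will denote the length of $H^i$.

For $v\mid p$, let $\fn\subset\fb\subset\fg_k$ be the nilpotent and Borel subalgebras given by the ordinary filtration. Let $\mathcal L_v$ be the image in $H^1(G_v,\fg_k)$ of the classes in $H^1(G_v,\fb)$ that become unramified in $H^1(G_v,\fb/\fn)$. Let $\mathrm{Sel}\subset H^1(G_{F,S\cup Q_j},\fg_k)$ be cut out by the $\mathcal L_v$. We estimate the terms of the Greenberg--Wiles formula for it. The long exact sequence for $\fn\subset\fb$ gives
\[
\length\mathcal L_v-h^0(G_v,\fg_k)\le h^1(G_v,\fn)-h^0(G_v,\fn)=[F_v:\Q_p]k+h^2(G_v,\fn).
\]
The last term is $O(1)$, because $\alpha_v$ has infinite order. Each real place contributes $-k$. Each $q\in Q_j$ contributes $h^0(G_q,\fg_k(1))=k+O(1)$. The global $h^0$ terms are $O(1)$. For large $j$, the dual Selmer group lies in the kernel of $H^1(G,\fg_k(1))\to\prod_i\fg_k/(\sigma_i-1)\fg_k$. This kernel has length $O(1)$ by \eqref{eq:kill}, since $H^1(G,\fg(1))$ and $H^2(G,\fg(1))$ are finitely generated over $V$. Altogether, $\length\mathrm{Sel}\le ek+O(1)$.

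Lift $b_0$ and $c_0$ to the universal GMA over $R_j$. Given $\partial\in\Der_\Lambda(R_j,V_k)$, send its scalars $y$ and its off-diagonal entries $b$ and $c$ to $V\oplus\epsilon V_k$ by
\begin{gather*}
y\mapsto x(y)+\epsilon z^2\partial y,\qquad c\mapsto x(b_0c)+\epsilon z^2\partial(b_0c),\\
b\mapsto x(bc_0)/z+\epsilon\bigl(z\,\partial(bc_0)-x(bc_0)\,\partial(b_0c_0)\bigr).
\end{gather*}
The Leibniz rule and the identity $(bc_0)(b_0c)=(b_0c_0)(bc)$ show that this defines an algebra homomorphism to $M_2(V\oplus\epsilon V_k)$. The resulting deformation of $\rho_x$ has its class in $\mathrm{Sel}$, and this class is $V$-linear in $\partial$. If the class vanishes, then the traces are constant, so $z^2\partial=0$. Finally, the embedding dimensions of the $R_j$ are bounded. This follows from the first paragraph of the proof of Proposition \ref{prop:pres}, since adding $e$ places increases each of $r$, $m$, $n$ by at most $e$. So the $z^2$-torsion in $\Der_\Lambda(R_j,V_k)$ has length $O(1)$, and \eqref{eq:der} follows.

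\emph{Step 3: the patched ring.} Choose $\cP=\Lambda\lb X_1,\dots,X_h\rb$, with $h\geq e$, and surjections $\cP\to R_j$ that all lift one surjection $\cP\to R_\emptyset$. Let $K_j$ be their kernels, and let $\mathfrak P\subset\cP$ be the preimage of $\p$. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. As $\cP$ is compact, there is a surjective ring homomorphism $\lim_{\mathcal U}:\cP^{\mathbb N}\to\cP$. Let $\cN$ be its kernel, and let $K_\infty$ be the image of $\prod_jK_j$.

We have $\cN=\cN^2$. Indeed, if $w_1,\dots,w_l$ generate $\m_\cP$, then $\m_\cP^{(l+1)k}\subset(w_1^k,\dots,w_l^k)\m_\cP^k$. So a null sequence is a sum of $l$ products of two null sequences.

A $\Lambda$-derivation $\cP\to V$ that kills $K_\infty$ also kills $K_j$ modulo $u^k$, for $\mathcal U$-almost all $j$; otherwise take the limit of a sequence of counterexamples. These derivations form a saturated submodule of $V^h$, whose rank is at most $e$ by \eqref{eq:der}. So $K_\infty$ contains $h-e$ elements with linearly independent differentials at $x$. They are part of a regular system of parameters of $\cP_{\mathfrak P}$, which has dimension $d+h$. Let $\cB$ be the completion of the quotient of $\cP_{\mathfrak P}$ by these elements. It is regular of dimension $d+e$, and it surjects onto the completion $\hat R_{\emptyset,\p}$.

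\emph{Step 4: the patched module.} Let $\Lambda_\infty=\Lambda\lb y_1,\dots,y_e\rb$ act on $M_j$, with the $1+y_i$ acting as the $\gamma_q$. Put $\fa=(y_1,\dots,y_e)$ and
\[
M_\infty=\varprojlim_k\ \textstyle\prod_{\mathcal U}M_j/\m_{\Lambda_\infty}^kM_j.
\]
Each of these ultraproducts is flat, hence free, over the finite ring $\Lambda_\infty/\m_{\Lambda_\infty}^k$. So $M_\infty$ is the completion of a free $\Lambda_\infty$-module, and $\mathrm{gr}_\fa M_\infty=(M_\infty/\fa)[y_1,\dots,y_e]$. The ring $\cP^{\mathbb N}$ acts on $M_\infty$, and $\prod_jK_j$ acts as zero.

Let $N_k$ be the localization of $M_\infty/\fa^k$ at the preimage of $\mathfrak P$ in $\cP^{\mathbb N}$. By Step 1, this localization inverts a sequence lifting $(f_j)$. So Lemma \ref{lem:hida}(3) gives $N_1\simeq M_\p^{\oplus2^e}$, on which $\cN$ acts as zero. Then $N_k$ is killed by $\cN^k=\cN$. It is therefore a module over $\cP_{\mathfrak P}/K_\infty$, and it is finitely generated because it is a successive extension of copies of $M_\p$.

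Let $N_\infty$ be the inverse limit of the completions of the $N_k$. It is a finitely generated $\cB\lb y_1,\dots,y_e\rb$-module. The $y_i$ form a regular sequence on it, with quotient $\hat M_\p^{\oplus2^e}$. As $M$ is free over $\Lambda$, this quotient has dimension $d$, so $\dim N_\infty=d+e$. By Lemma \ref{lem:hida}(2), each $y_i^2/(1+y_i)$ acts as an element of $\ker(\cB\to\hat R_{\emptyset,\p})$. So $N_\infty$ is finitely generated over the domain $\cB$, and its support is all of $\Spec\cB$ by dimension. Hence $N_\infty\otimes_\cB\hat R_{\emptyset,\p}$ has full support. The $y_i$ act nilpotently on this module, so $\hat M_\p$ has full support over $\hat R_{\emptyset,\p}$ as well.
\end{proof}

\subsection{Connectedness}

\begin{prop}\label{prop:conn}
Under {\rm(i)--(iii)}, $R^c$ is finite over $\Lambda$. Every weight two point of $R^c$ on which $W_{\rm tor}$ acts trivially comes from a cusp form in $\Pi$.
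\end{prop}

\begin{proof}
Let $\mathcal X=\Spec R^c/\varpi$ and $\mathcal Y=\Supp M/\varpi M\subset\mathcal X$. The $p$-group $W_{\rm tor}$ acts trivially at points of characteristic $p$, so $\mathcal X\subset\Spec R_\emptyset$ as sets. The set $\mathcal Y$ has dimension $d$ and is finite over $\Lambda/\varpi$. Its intersection with $V(J)$ has dimension at most $1+\fd_F$. Its intersection with the locus $\alpha_v=1$ has dimension at most $d-[F_v:\Q_p]$. By (ii), both bounds are at most $d-2$. So every closed subset of $\mathcal Y$ of dimension at least $d-1$ contains a good prime.

Let $\mathcal X_1$ be the union of the components of $\mathcal X$ contained in $\mathcal Y$, and $\mathcal X_2$ the union of the others. Since $\mathcal Y$ contains a good prime, $\mathcal X_1$ is nonempty by Proposition \ref{prop:patch}. If $\mathcal X_2$ were nonempty, then $\mathcal X_1\cap\mathcal X_2$ would have dimension at least $d-1$, by Corollary \ref{cor:spec}(1). It would then contain a good prime, contradicting Proposition \ref{prop:patch}. So $\mathcal X=\mathcal Y$. It follows that $R^c/\m_\Lambda R^c$ is Artinian, and so $R^c$ is finite over $\Lambda$.

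By Corollary \ref{cor:spec}(2), every component of $\Spec R^c$ has dimension $d+1$. Take a component through a point as in the statement. It lies in $\Spec R_\emptyset$, because $\cO[W_{\rm tor}][1/p]$ is a product of fields. Its special fibre is a subset of $\mathcal Y$ of dimension $d$, so it contains a good prime. The component therefore lies in $\Supp M$, and we conclude by Lemma \ref{lem:hida}(1).
\end{proof}

\subsection{Base change and the proof of Theorem A}\label{ss:bc}

We now drop (i)--(iii).

\begin{prop}\label{prop:finite}
The ring $R^c$ is finite over $\Lambda$, and each of its weight two points comes from a cusp form in $\Pi$.
\end{prop}

\begin{proof}
We build a totally real extension $F'/F$ in two solvable Galois steps, each linearly disjoint from the field cut out by $\chi\omega^{-1}$. First adjoin a real biquadratic field, disjoint from $F$, in which $p$ splits. Its units have $p$-adic rank $3$, so any totally real $F'$ containing it has even degree and $\fd_{F'}\le[F':\Q]-4$. Then use \cite[Lem.\ 4.1.2]{CHT08}, which provides solvable extensions with prescribed completions at finitely many places. At the places above $S$ and prime to $p$, prescribe an extension over which $\rho$ is unramified. At $v\mid p$, prescribe a nontrivial abelian $p$-extension whose norm group meets $\mu_{p^\infty}(F_v)$ trivially.

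Use primes for the objects attached to $F'$ and its set of $p$-adic places. Conditions (a)--(c), (i) and (ii) hold for $F'$. Restriction gives a map $E'\to E$, and $W'_{\rm tor}$ acts trivially on $R$ by the condition on norms. A cusp form in $\Pi$ stays cuspidal over $F'$, by Lemma \ref{lem:dense}, so (iii) holds as well. Restriction is injective on $H^1(G,\chi)$, so $B'$ generates $B$ by \eqref{eq:BC}. Hence $\Spec R^c=\Supp B$ maps into $\Spec R'^c=\Supp B'$.

Let $\p$ be a prime of $R^c$ above $\m_\Lambda$. It lies above $\m_{\Lambda'}$, and so above $\m_{R'}$ by Proposition \ref{prop:conn}. Every element of $G_F$ has a power in $G_{F'}$, so all traces modulo $\p$ are algebraic over $\F$. They therefore lie in $\F$, and $\p$ is maximal. This proves finiteness.

A weight two point of $R^c$ becomes cuspidal and modular over $F'$, by Proposition \ref{prop:conn}. By solvable descent \cite[Lem.\ 2.2.2]{BGGT14}, it comes from a cusp form over $F$. That form is nearly ordinary because its base change is \cite[\S5.1]{Ger19}, so it lies in $\Pi$.
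\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{prop:finite} and Corollary \ref{cor:spec}(2), $R^c$ is Cohen--Macaulay of dimension $d+1$, with dualizing module $\Sym^dB$. Being finite over the regular ring $\Lambda$, it is free over $\Lambda$.

Let $x$ be a weight two point of $R^c$, coming from a cuspidal representation $\pi$. A tangent vector at $x$ relative to $\Lambda$ gives a class in $H^1(G,\ad^0\rho_x)$, which determines it. At $v\mid p$, the corresponding deformation is an extension of a potentially unramified representation by the Tate twist of another. It is therefore potentially semistable. Since the local components of $\pi$ are generic, we have $H^1_g=H^1_f$ at $v\mid p$ and $H^1=H^1_f$ at $v\nmid p$ (see \cite[\S1]{NT23}). So the class lies in $H^1_f(F,\ad\rho_x)$. Newton and Thorne \cite[Thm.\ B]{NT23} have shown that this group vanishes for every non-CM regular algebraic cuspidal representation of $\mathrm{GL}_2$ over a totally real field. Our $\pi$ is not CM, by Lemma \ref{lem:dense}.

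Thus, for each finite order character $\zeta$ of $W_0$, the fibre $R^c\otimes_{\Lambda,\zeta}\Qpb$ is reduced, and all its points factor through $\h$. These $\zeta$ are Zariski dense in $\Spec\Lambda$, and $R^c$ is $\Lambda$-free. So $R^c\to\h$ is an isomorphism. By Lemma \ref{lem:xi}, $R\to\fH$ is then an isomorphism too, and it carries $J$ to $\I$. Part (2) is now Proposition \ref{prop:pres}.
\end{proof}

\section{Singularities and other applications}\label{s:app}

In this section we deduce the remaining results from the presentation. We identify $R$ with $\fH$ and $R^c$ with $\h$.

\subsection{Noncommutative modularity}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{lem:xi}, $\dim\h/I=1+\fd_F<\dim\h$. So $I$ contains a non-zero divisor, and $E\otimes_RQ(\h)\simeq M_2(Q(\h))$. Since $\rho(G)$ spans $E$, the question is whether $E\otimes_R\h$ is torsion-free. The module $B=\cA_1/\bx$ is MCM, so only $C\otimes_R\h$ is in doubt.

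Take Koszul homology in Proposition \ref{prop:generic}(2). As $\bx$ is regular on $\cC$, we get from \eqref{eq:special} an exact sequence
\[
0\to H_1(\bx,\cK)\to C\otimes_R\h\to\cC/\bx.
\]
The right-hand term is MCM, and the left-hand term is supported on $V(I)$. So $H_1(\bx,\cK)$ is the torsion submodule. It vanishes if and only if $\bx$ is regular on $\cK$. Now $\cK$ is Cohen--Macaulay of dimension $\ell+1$, so this happens if and only if $\dim\cK/\bx=1$. The support of $\cK/\bx$ is $\Spec\h/I$, so the condition is $\fd_F=0$. For abelian $F$, this is Brumer's theorem.
\end{proof}

\subsection{The Gorenstein property}

\begin{proof}[Proof of Corollary C]
The formula for the type follows from Theorem A(3). It shows that $\h_\q$ is Gorenstein exactly when $m(\q)=1$. Suppose this holds, and localize $\cO\lb t,Z\rb$ at $\q$. There are invertible matrices with $U_1\Phi U_2=\mathrm{diag}(1,\dots,1,\det\Phi)$. Put $Z'=U_2^{-1}Z$. The ideal defining $\h_\q$ is generated by the first $m-1$ rows of $Z'$, the last row of $Z'\Psi$, $\det\Phi$, and the $g_i$. These are $mn+r-d$ elements, which is the height of the ideal. So $\h_\q$ is a complete intersection.

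For the examples, let $p=5$ and $K=\Q(\sqrt{-47})$, with quadratic character $\chi$. The prime $5$ is inert in $K$, and $K$ has class number $5$. So we are in the classical setting with $N=47$, and $\h\ne0$ over $\Q$. By the Scholz--Reichardt theorem, there is a Galois extension $F/\Q$ whose group $\mathcal G$ is extraspecial of order $p^{2k+1}$. Its degree is odd, so it is totally real, and (a)--(c) hold with $S$ the set of places above $5\cdot47$. By base change, $\h\neq0$ over $F$.

Let $\mathcal Z$ be the centre of $\mathcal G$, which is also its commutator subgroup, and let $F_0=F^{\mathcal Z}$. We may identify $\mathcal Z$ with the Galois group of the cyclotomic $\Z_p$-extension of $KF$ over that of $KF_0$. Let $Y$ and $Y_0$ be the minus parts of the unramified Iwasawa modules of $KF$ and $KF_0$, tensored with $\Qpb$. Then $Y_0$ is the space of $\mathcal Z$-coinvariants of $Y$. For a $p$-extension of CM fields without $p$th roots of unity and with $\mu^-=0$, Kida's formula \cite{Kid80} says that $\lambda^-$ grows at least by the degree of the extension of cyclotomic $\Z_p$-fields. Here $\mu^-=0$ by Ferrero--Washington, and $\lambda^-(K)\ge1$. So $\dim Y\ge p\dim Y_0>0$, and $\mathcal Z$ acts nontrivially on $Y$.

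Let $F_\infty$ be the cyclotomic $\Z_p$-extension of $F$. Choose a character $\eta$ of $\Gal(F_\infty/F)$ that occurs in the part of $Y$ where $\mathcal Z$ acts nontrivially, and extend it to $G_\Q$. By inflation--restriction and (a),
\[
H^1_c(G,\chi\eta)=\Hom_{\Gal(F_\infty/F)}(Y,\eta).
\]
This is a representation of $\mathcal G$ that is nontrivial on $\mathcal Z$, so its dimension is at least $p^k$. By \eqref{eq:BC}, the point $\q$ of $\cO\lb\Gamma\rb[1/p]$ where $\tilde\chi=\chi\eta$ lies in $\Supp B=\Spec\h$ and has $m(\q)\ge p^k$.
\end{proof}

\begin{rem}
These points have parallel weight. The parallel weight locus is cut out by a regular sequence, so restricting to it does not change the type.
\end{rem}

\subsection{Geometry of the ordinary eigencurve}

We return to the classical setting, and first compare definitions. Since $p\nmid\phi(N)$, the group $\Gamma$ is a copy of $\Z_p$ generated by the image of $I_p$. So a representation that is ordinary in the sense of \cite[\S5.9]{WWE18} has a unique twist by $\kappa$ times a character of $\Gamma$ with determinant $\delta$. Conversely, each of our nearly ordinary representations arises in this way from a unique ordinary one. (That paper allows any lift of idempotents. All such lifts are conjugate, and every unit of a GMA is a lower triangular matrix times an upper unipotent one, so this makes no difference.) Twisting therefore identifies $E$ and $R$ with $E^{\rm ord}_{\bar D}$ and $R^{\rm ord}_{\bar D}$.

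The forms in $\Pi$ are twists of ordinary forms of tame level $N$. So our isomorphism $R\to\fH$ factors through the surjection onto the Hecke algebra constructed in \cite[\S7.1]{WWE18}, and the two Hecke algebras agree. In both cases $\h$ is the quotient by the annihilator of $\I$.

\begin{proof}[Proof of Theorem D]
(1) Here $r=1$ and $R/J=\Lambda$, so we may take $\cO\lb t\rb=\Lambda$ in Theorem A. The action on $H$ is faithful by Theorem B. By \cite[\S3.4]{WWE18}, we have $H^+\simeq\h$, the module $H^-$ is dualizing, and $CH^-\subset IH^+$. A generator of $H^+$ gives a map $B\to H^-$. Both modules are dualizing, so this map is an isomorphism multiplied by some $y\in\h$. Then
\[
IH^+=CBH^+=yCH^-\subset yIH^+.
\]
Since $I\ne0$, Nakayama's lemma shows that $y$ is a unit. Hence $H\simeq B\oplus\h$.

(2) Poitou--Tate duality and \eqref{eq:BC} identify $B/\I B$ with $X_\chi(1)$ and $C/\I C$ with $\mathfrak X^\#_{\chi^{-1}}(1)$. This is the computation in \cite[\S4.1]{WWE17}, where $X_\theta=0$ is needed only for the freeness of the second module. Let $\Phi_0$ and $\Psi_0$ be the reductions of $\Phi$ and $\Psi$ modulo $Z$. The presentation gives
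\[
\I/\I^2=\Bigl(\bigoplus\Lambda z_{ij}\Bigr)/(\Phi_0Z,Z\Psi_0)=B/\I B\otimes_\Lambda C/\I C.
\]

The complex $\mathrm R\Gamma(G,\tilde\chi^{-1})$ is represented by a map $\Lambda^n\to\Lambda^{n-1}$ in degrees $1$ and $2$. Its cokernel is $X_\theta$, by \cite[\S6.3]{WWE18}. By \eqref{eq:BC}, the cokernel of its transpose is $C/\I C$, which is also presented by $\Psi_0$. So the maximal minors of $\Psi_0$ generate $\Fitt_\Lambda(X_\theta)$, and $\dim C\otimes k(\q)=s(\q)+1$.

Write $(-)^\vee$ for the $\Lambda$-dual, and identify $B$ with $\h^\vee\subset\fH^\vee=M_\Lambda$. By Lemma \ref{lem:xi}, $\I\cong I$ and $\fH^\vee/\h^\vee\simeq\Lambda$. Restriction is a surjection
\[
\fH^\vee\to I^\vee=\Hom_\h(I,B),\qquad\lambda\mapsto(z\mapsto z\lambda).
\]
The sequence $\bx$ is regular on $\cA_0/(Z)$, because $\dim\h/I=1$. The ideal $(Z)\subset\cA_0$ is MCM. So $I=(Z)/\bx(Z)$, and $\Hom_\h(I,B)=\Hom((Z),\cA_1)/\bx$. By Lemma \ref{lem:mu}, the map $\mu:z_{ij}\mapsto\Delta_jb_i$ generates $I^\vee/\h^\vee\simeq\Lambda/\xi_\chi$. This module is nonzero, so any lift $\tilde\mu\in\fH^\vee$ generates $\fH^\vee/\h^\vee$. Therefore
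\[
\fH^\vee=B\oplus\Lambda\tilde\mu,\qquad\I\fH^\vee=IB+\mu(I)=IB+\textstyle\sum_j\Delta_jB.
\]
This gives the second isomorphism in (2).

(3) The embedding dimension follows from $\fH=\Lambda\oplus\I$ and the formula for $\I/\I^2$. The formula for $M_\Lambda/\I M_\Lambda$ shows that the type is $1$ if $s(\q)=0$, and $m(\q)+1$ otherwise. Finally, suppose $s(\q)=0$. Then over $\Lambda\lb Z\rb_\q$ we can append a column $w$ to $\Psi$ to obtain an invertible matrix. The ideal defining $\fH_\q$ is generated by the entries of $Z\Psi$ and $\Phi Zw$. These are $mn$ elements, which is its height, so $\fH_\q$ is a complete intersection.
\end{proof}

\end{document}
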